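\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\PS}{(\overline{\Psi})}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\VV}{\mathcal{V}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\begin{center}
{\large\textbf{MAXIMAL AND SUBELLIPTIC ESTIMATES FOR ANALYTIC SYMBOLS WITH MULTIPLE CHARACTERISTICS}}
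\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\noindent\textbf{Abstract.} Let $p$ be a complex-valued real-analytic symbol. We prove that the semiclassical operator $p^w$ controls, up to $O(h)$, every operator whose symbol is dominated by $|p|$ if and only if $p$ satisfies condition $\PS$. In particular $p^w$ then controls its own real and imaginary parts. Nothing is assumed on the multiplicity of the characteristics, on their type, or on the range of $p$. Under the same condition we find the optimal subelliptic weight in terms of the Poisson brackets of $\re p$ and $\im p$, and we obtain a two-sided formula for the smallest singular value. For smooth symbols the a priori estimates hold with remainder $O(h^{1-\eps})$. The sufficiency part of the Egorov--H\"ormander theorem and the subelliptic estimates for quadratic operators with zero singular space are special cases, and neither is used in the proof.

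\medskip
\noindent\textbf{Key words.} Subelliptic estimates, maximal estimates, multiple characteristics, condition $(\Psi)$, pseudospectrum, Wick quantization.

\medskip
\noindent\textbf{2020 AMS Subject Classification.} 35H20, 35S05, 35B45, 47A10.

\section{Introduction}

\subsection{Known facts about subelliptic estimates}

The subelliptic properties of non-selfadjoint operators are described by two theories, one for simple characteristics and one for double characteristics. We recall both in semiclassical form.

Throughout, $a^w=a^w(x,hD_x)$, $0<h\le1$, is the Weyl quantization of $a(X)$, where $X=(x,\xi)\in\rr^{2n}$. Unmarked norms are $L^2$ norms. The class $S(m)$ consists of the symbols all of whose derivatives are $O(m)$. We write $H_a=\partial_\xi a\cdot\partial_x-\partial_xa\cdot\partial_\xi$. For $p=p_1+ip_2$ with $p_1,p_2$ real, and a word $I=(i_1,\dots,i_k)\in\{1,2\}^k$ of length $|I|=k\ge1$, we put
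$$p_I=H_{p_{i_1}}\cdots H_{p_{i_{k-1}}}p_{i_k}.$$

The symbol $p$ satisfies \emph{condition $\PS$} in an open set $\Omega$ if the following holds for every smooth non-vanishing function $e$ on an open subset of $\Omega$: the function $\im(ep)$ never passes from positive to negative values along an integral curve of $H_{\re(ep)}$ on which $\re(ep)=0$. It suffices to check this near each zero of $p$ where $dp\ne0$, for a single $e$ with $d\re(ep)\neq0$. This is \cite[Theorem 26.4.12]{Ho}, where homogeneity plays no role for this point.

The condition holds whenever $0$ is not an interior point of $p(\Omega)$, for instance when $\re p\ge0$. Indeed, a change of sign makes $p$ wind around $0$ along the boundary of a thin rectangle built on the integral curve.

\medskip

The first theory is due to Egorov \cite{Eg} and H\"ormander \cite[Chapter 27]{Ho}; see \cite{DSZ} for the semiclassical setting. Assume that $\PS$ holds and that $p$ is of \emph{finite type}, which means that at each point some $p_I$ with $|I|\le r$ is non-zero. Then, microlocally,
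\begin{equation}\label{egorov}
h^{1-1/r}\|u\|\lesssim\|p^wu\|.
\end{equation}
Under the same hypotheses one has the \emph{maximal estimate}
\begin{equation}\label{maxi}
\|(\re p)^wu\|+\|(\im p)^wu\|\lesssim\|p^wu\|+h\|u\|.
\end{equation}
It belongs to Nourrigat's theory of subelliptic systems \cite{No1,No2}; see also \cite{BCN} for real symbols, and \cite{HN,AMY,Mo} for polynomials in vector fields. Finite type forces $dp\neq0$ at the zeros of $p$. Without finite type, \eqref{maxi} is classical for principally normal operators \cite[Chapter 28]{Ho}. Under $\PS$ alone, at simple characteristics, the work of Dencker \cite{De} and Lerner \cite{Le} gives a local lower bound of order $h^{3/2}$.

The second theory starts from the Hessian of $p$ at a double zero. Sj\"ostrand \cite{Sj} and H\"ormander \cite{Ho2} treated symbols which are transversally elliptic or take their values in a proper sector. Kinetic equations lead to symbols that only satisfy $\re p\ge0$ \cite{HSS}. To a quadratic form $q$ with $\re q\ge0$, Hitrik and Pravda-Starov \cite{HP1} attached a singular space. Pravda-Starov \cite{PS} proved that when this space is zero,
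\begin{equation}\label{source}
\big\|\big(\langle X\rangle^{2/(2k_0+1)}\big)^wu\big\|\lesssim\|q^wu\|+\|u\|\qquad(h=1).
\end{equation}
Here $k_0$ is the least integer for which the forms $H_{\im q}^{2j}\re q$, $0\le j\le k_0$, have no common zero other than the origin. Resolvent estimates for accretive symbols with such Hessians followed in \cite{HP2}.

The exponent in \eqref{source} is explained informally in \cite{PS} by the fact that $q$ is of finite type away from the origin. This suggests that one theorem lies behind \eqref{egorov}, \eqref{maxi} and \eqref{source}, with no hypothesis on the Hessian, on the type, or on the sign of $\re p$. We prove such a theorem here.

\subsection{Statement of the main results}

An \emph{analytic family} in $\Omega$ is a set of symbols $p(\cdot\,;\omega)$, $\omega\in\mathcal O$, where $p$ is real-analytic in $\Omega\times\mathcal O'$, the set $\mathcal O'$ is open in a Euclidean space, and $\mathcal O$ is any relatively compact subset of $\mathcal O'$. Smooth families are defined in the same way. Cutoff functions are real-valued.

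\begin{theorem}\label{th1}
Let $p$ be a complex-valued real-analytic function in an open set $\Omega\subset\rr^{2n}$. The following are equivalent.
\begin{enumerate}
\item[(i)] $p$ satisfies $\PS$ in $\Omega$.
\item[(ii)] For every $\chi\in C_0^\infty(\Omega)$ there is $C$ such that, for $u\in L^2(\rr^n)$ and $0<h\le1$,
$$\|(\chi\re p)^wu\|+\|(\chi\im p)^wu\|\le C\big(\|(\chi p)^wu\|+h\|u\|\big).$$
\item[(iii)] For every $\chi\in C_0^\infty(\Omega)$ and every $b\in S(1)$ with $|b|\le|\chi p|$, there is $C$ such that, for $u\in L^2(\rr^n)$ and $0<h\le1$,
$$\|b^wu\|\le C\big(\|(\chi p)^wu\|+h\|u\|\big).$$
\end{enumerate}
The constants are uniform when $p$ runs through an analytic family satisfying $\PS$ and $b$ stays bounded in $S(1)$. If $p$ is only smooth, then \emph{(i)} implies \emph{(ii)} and \emph{(iii)} with $h\|u\|$ replaced by $h^{1-\eps}\|u\|$, for every $\eps>0$.
\end{theorem}

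Statement (iii) is the counterpart, for complex symbols and at the level $O(h)$, of the principle proposed by Fefferman \cite{Fe} that a priori estimates can be read off from the size of the symbols. Theorem~\ref{th1} says that $\PS$ is its exact range of validity among analytic symbols.

By a dyadic decomposition, (ii) gives
$$\|P^*u\|_{L^2}\le C_K\big(\|Pu\|_{L^2}+\|u\|_{H^{m-1}}\big),\qquad u\in C_0^\infty(K),$$
for every properly supported classical operator $P$ of order $m$ whose principal symbol is analytic and satisfies $\PS$.

Analyticity cannot be dropped from (ii). Take $p=\xi+ie^{-1/|x|}$ on $\rr^2$ and $k=\log(1/h)$. Let $u=\zeta(x)\exp\big(h^{-1}\int_0^xe^{-1/|s|}ds\big)$, where the cutoff $\zeta$ equals $1$ on $[-1,0]$ and decreases to $0$ on $[0,1/(2k)]$. Then $\|p^wu\|+h\|u\|\lesssim hk^{1/2}$. On the other hand $\|hu'\|\gtrsim hk$, because $u$ varies by a fixed amount on an interval of length $O(k^{-2})$.

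\medskip

The second result identifies the subelliptic gain. Put
\begin{equation}\label{defM}
M_r(X)=h+\sum_{|I|\le r}\big(h^{|I|-1}|p_I(X)|\big)^{1/|I|},\qquad
\rho(X)=\big(|p(X)|^2+|dp(X)|^4+h^2\big)^{1/4}.
\end{equation}
On compact sets, $M_r\lesssim\rho^2$. A \emph{weight} is a positive function $w$, which may depend on $h$ and on the parameters, such that uniformly on compact sets
$$w\lesssim\rho^2,\qquad|\partial^\alpha w|\le C_\alpha\,w\,\rho^{-|\alpha|}.$$

\begin{theorem}\label{th2}
Let $p$ run through an analytic family satisfying $\PS$ in $\Omega$, and let $\Omega_0\Subset\Omega$ be open. There is $r_0$ such that, for $r\ge r_0$ and every weight $w$, the estimate
\begin{equation}\label{west}
\|(\chi w)^wu\|\le C_\chi\big(\|(\chi p)^wu\|+h\|u\|\big),\qquad u\in L^2(\rr^n),\quad 0<h\le1,
\end{equation}
holds for all $\chi\in C_0^\infty(\Omega_0)$ if and only if $w\lesssim M_r$ on every compact subset of $\Omega_0$.

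The condition $w\lesssim M_r$ is sufficient for every $r\ge1$. It remains sufficient for smooth families if $h\|u\|$ is replaced by $h^{1-\eps}\|u\|$, $\eps>0$.
\end{theorem}

Taking the spectral parameter as the parameter of the family, we obtain the size of the resolvent, whenever it is much smaller than $h^{-1}$.

\begin{corollary}\label{cor}
Let $p\in S(1)$ be real-analytic on $\rr^{2n}$. Let $K\subset\cc$ be a compact set such that $|p(X)-z|\ge c>0$ for $z\in K$ and large $|X|$. For $r$ large enough,
$$h+\inf_{\|u\|=1}\|(p^w-z)u\|\ \sim\ h+\inf_{X\in\rr^{2n}}\sum_{|I|\le r}\big(h^{|I|-1}|(p-z)_I(X)|\big)^{1/|I|},$$
uniformly for $0<h\le1$ and for all $z\in K$ such that $p-z$ satisfies $\PS$. These include all $z\in K$ that are not interior to the range of $p$.
\end{corollary}

For a smooth symbol of finite type, the choice $w=h^{1-1/r}$ with $\eps<1/r$ gives \eqref{egorov}. For $q$ as in \eqref{source}, the weight $w=h\langle h^{-1/2}X\rangle^{2/(2k_0+1)}$ satisfies $w\lesssim M_{2k_0+1}$. Dilating and letting $h\to0$ in \eqref{west} then gives \eqref{source}. In the same way, Theorem~\ref{th1} gives \eqref{maxi}, with $h=1$, for every quadratic form satisfying $\PS$, whatever its singular space. Our results say nothing below the level $h$, where lower order terms matter.

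\medskip

We now describe the proof. A Calder\'on--Zygmund decomposition, as in Beals and Fefferman \cite{BF}, reduces the problem to operators $\partial_t-h^{-1}f(t)^w$, with no bound on the type. A simple energy estimate controls $\partial_tu$ except near the finitely many times at which $f$ and its gradient degenerate. If the maximal estimate failed, Hardy's inequality at these times would produce a box where $u$ almost solves the equation and grows sublinearly in time.

Along the bicharacteristics of $f(t_1)$, for a suitable $t_1$, the wave packet transform of $u$ then converges to a tempered solution of a Cauchy--Riemann equation with polynomial coefficients. Condition $\PS$ makes its logarithm subharmonic, and a Liouville theorem concludes.

The two-dimensional models are those of \cite[Chapter 27]{Ho}, and the use of limiting models to prove maximal estimates goes back to Helffer and Nourrigat \cite{HN}. Here the models are reached through weak limits only. This is why the proof needs neither finite type nor a second microlocal partition of unity.

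\section{Proof of Theorem~\ref{th1}}\label{s2}

Both theorems rest on the following proposition, which is proved in Section~\ref{s4}. Fix $0<\delta\le1$, integers $d\ge r\ge1$, a constant $C_0$, and a bounded set of real-valued functions $f(t,X)$ in $C_b^\infty(\rr\times\rr^{2N})$. Put
$$\DD_j=\{|t|\le j\delta,\ |X|\le j\delta\},\qquad L=\partial_t-h^{-1}f(t)^w,\qquad f_{jk}(t,t',X)=H_{f(t')}^j\partial_t^kf(t,X).$$
The operator $-ihL$ has symbol $\tau+if$. We denote by $f_I$ the iterated brackets of $\tau$ and $f$ which contain at least one factor $f$; they do not depend on $\tau$.

We call $(f,h)$ \emph{admissible} if, for $(t,X)\in\DD_4$ and $|t'|\le4\delta$,
\begin{gather}
f(t,X)>0,\ t<t'\ \Longrightarrow\ f(t',X)\ge0,\label{H1}\\
|\partial_t^{d+1}g|\le C_0\Big(h+\sum_{k\le d}|\partial_t^kg|\Big)\quad\text{for }g=f,\ \partial_{X_1}f,\dots,\partial_{X_{2N}}f,\label{H2}\\
\sum_{j+k=d+1}|f_{jk}|\le C_0\Big(h+\sum_{j+k\le d}|f_{jk}|\Big).\label{H3}
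\end{gather}
The wave packet transform $W$, which acts in the variables other than $t$, is recalled in Section~\ref{wick}.

\begin{proposition}\label{key}
\emph{(a)} There is $C$ with the following property. Let $(f,h)$ be admissible, and let
\begin{equation}\label{Lam}
1\le\Lambda\le1+\inf_{\DD_4}\sum_{|I|\le r}|h^{-1}f_I|^{1/|I|}.
\end{equation}
If $u\in\mathcal S(\rr^{1+N})$ vanishes for $|t|\ge\delta$, and $\Gamma=|W\partial_tu|+\Lambda|Wu|$, then
\begin{equation}\label{keyest}
\|\partial_tu\|+\Lambda\|u\|\le C\big(\|Lu\|+\|u\|+\|\Gamma\|_{L^2(|X|\ge\delta)}\big).
\end{equation}

\emph{(b)} Consider a sequence of admissible pairs and of numbers $\Lambda\to\infty$ with $h\Lambda\to0$. Assume that $f_{jk}(0,t',0)=O(h\Lambda^{j+k+1})$ for $j+k\le d$ and $|t'|\le1/\Lambda$. Then, along a subsequence, there are unit vectors $v\in L^2(\rr^N)$ with $\|X^wv\|\to0$ and $\|f(t)^wv\|=O(h\Lambda)$ for $|t|\le1/\Lambda$.
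\end{proposition}

When $N=0$, part (a) follows from the case $N=1$ by tensoring with a Gaussian, and in part (b) one takes $v=1$.

\subsection{Simple characteristics}

\begin{lemma}\label{local}
Let $p$ run through an analytic family satisfying $\PS$ and $|p|+|dp|\ge c>0$ in an open set $\Omega$. For $\chi\in C_0^\infty(\Omega)$ and $r\ge1$,
\begin{equation}\label{locest}
\|(\chi\bar p)^wu\|+\big(\inf_\Omega M_r\big)\|\chi^wu\|\lesssim\|(\chi p)^wu\|+h\|u\|.
\end{equation}
For a smooth family the same holds with $h^{1-\eps}\|u\|$ in place of $h\|u\|$.
\end{lemma}

\begin{proof}
We have $(\chi_1\chi p)^w=\chi_1^w(\chi p)^w+O(h)$ for any cutoff $\chi_1$. By compactness and a partition of unity, we may therefore assume that $\chi$ is supported close to one point, say $0$, and that $\omega$ is close to some $\omega_0\in\overline{\mathcal O}$. If $p(0;\omega_0)\ne0$, the estimate follows from ellipticity.

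Otherwise, choose linear symplectic coordinates $(t,\tau,X)$, with $X\in\rr^{2N}$ and $N=n-1$, such that $\partial_\tau p(0;\omega_0)\ne0$. By the preparation theorem, near $(0;\omega_0)$,
$$p=e\cdot\big(\tau+\phi(t,X;\omega)\big),\qquad e\ne0,$$
with $e$ and $\phi$ analytic. Cut off $\phi$ outside a neighborhood of the origin. Let $\kappa_t$ and $\UU(t)$ be the flow and the propagator of $\re\phi$ (Section~\ref{wick}), and put $f(t,X)=\im\phi(t,\kappa_tX)$. Then
\begin{equation}\label{nf}
\UU^*(hD_t+\phi^w)\UU=hD_t+if^w+O(h).
\end{equation}
Moreover, the symplectic map $(t,\tau,X)\mapsto(t,\tau-\re\phi(t,\kappa_tX),\kappa_tX)$ pulls $\tau+\phi$ back to $\tau+if$. So $\PS$ gives \eqref{H1} for small $\delta$.

The ring of analytic germs in $(t,t',X,\omega)$ at $(0,0,0,\omega_0)$ is Noetherian. Hence, for all large $d$, the $f_{jk}$ with $j+k=d+1$ belong to the ideal generated by those with $j+k\le d$. This gives \eqref{H3} for small $\delta$ and $\omega$ near $\omega_0$. The same argument gives \eqref{H2}.

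By Leibniz' rule, $(p/e)_I$ is a combination of the $p_J$, $|J|\le|I|$, with bounded coefficients, and conversely. For $|J|\le|I|\le r$ we have $h^{|I|-1}|p_J|\le M_r^{|I|}$. Thus $p$ and $p/e$ have comparable functions $M_r$, and \eqref{Lam} allows a choice of $\Lambda$ with $h\Lambda\gtrsim\inf_\Omega M_r$.

Apply \eqref{keyest} to $v=\zeta(t)\,\UU^*\chi^wu$, where $\zeta$ has small support and equals $1$ near $\supp\chi$. If $\supp\chi$ is small enough, the last term of \eqref{keyest} is $O(h^\infty)\|u\|$. We obtain
$$\|(hD_t-if^w)v\|+h\Lambda\|v\|\lesssim\|(hD_t+if^w)v\|+h\|u\|.$$
By \eqref{nf}, its adjoint, and the ellipticity of $e$, this is \eqref{locest}.

For a smooth family we use Malgrange's preparation theorem, and a partition $\sum\zeta_j(t)^2=1$ with $\zeta_j$ supported in $|t-t_j|\le\delta h^\eps$ and $\zeta_j'=O(h^{-\eps})$. Rescaling time turns $f$ into $h^\eps f(t_j+h^\eps t,X)$. If $(d+1)\eps\ge1$, the left-hand sides of \eqref{H2} and \eqref{H3} are then $O(h)$, and \eqref{Lam} holds with $\max(1,h^\eps\Lambda)$ in place of $\Lambda$. Applying \eqref{keyest} to each $\zeta_jv$ and summing the squares gives \eqref{keyest} for $v$, with $h^{-\eps}\|v\|$ in place of $\|v\|$.
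\end{proof}

\subsection{Arbitrary characteristics}\label{CZ}

We prove that (i) implies (ii). Multiply $p$ by a cutoff equal to $1$ near $\supp\chi$. The function $\rho$ of \eqref{defM} is then bounded and Lipschitz, and $\rho\ge h^{1/2}$. Hence $g=\rho^{-2}dX^2$ is an admissible metric for the semiclassical Weyl calculus \cite[Sections 18.4--18.6]{Ho}, with gain $h/\rho^2$, and $p\in S(\rho^2,g)$.

Fix a small $c>0$. Take a partition of unity $\sum\chi_j^2=1$, bounded in $S(1,g)$, with $\chi_j$ supported in $B_j=B(X_j,c\rho_j)$, where $\rho_j=\rho(X_j)$ and the balls $4B_j$ have bounded overlap. Let $\tilde\chi_j=\tilde\chi((X-X_j)/\rho_j)$ equal $1$ on $B_j$ and be supported in $2B_j$. Put $u_j=(\chi_j\chi)^wu$.

The calculus with $\ell^2$-valued symbols gives $\sum\|u_j\|^2\lesssim\|u\|^2$. For $a\in S(\rho^2,g)$ all its remainders are $O(\rho^2\cdot h/\rho^2)=O(h)$, so it also gives
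\begin{equation}\label{sum}
\|(\chi a)^wu\|^2+h^2\|u\|^2\sim\sum_j\|(\tilde\chi_ja)^wu_j\|^2+h^2\|u\|^2.
\end{equation}

For the balls which meet $\supp\chi$, write $X=X_j+\rho_jZ$, $|Z|<4c$. This replaces $h$ by $h_j=h/\rho_j^2$, and $\rho_j^{-2}p$ by
\begin{equation}\label{fam}
\alpha_j+\beta_j\cdot Z+\int_0^1(1-s)\,p''(X_j+s\rho_jZ)Z^2\,ds,\qquad|\alpha_j|^2+|\beta_j|^4+h_j^2=1.
\end{equation}
These symbols satisfy $\PS$. They form an analytic family with parameters $(\alpha_j,\beta_j,X_j,\rho_j,\omega)$, because \eqref{fam} is analytic also across $\rho_j=0$. The function $M_r$ attached to \eqref{fam} and $h_j$ is $\rho_j^{-2}M_r(X_j+\rho_jZ)$.

If $h_j\le1/2$, Lemma~\ref{local} applies, provided $c$ is small. It gives
\begin{equation}\label{cell}
\|(\tilde\chi_j\bar p)^wu_j\|+\big(\inf_{4B_j}M_r\big)\|\tilde\chi_j^wu_j\|\lesssim\|(\tilde\chi_jp)^wu_j\|+h\|u_j\|.
\end{equation}
If $h_j>1/2$, this is trivial, since the left-hand side is $O(\rho_j^2)\|u_j\|$. Summing with \eqref{sum} proves (ii). In the smooth case the remainder in \eqref{cell} is $\rho_j^2h_j^{1-\eps}\|u_j\|\lesssim h^{1-\eps}\|u_j\|$.

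\subsection{The other implications}

Clearly (iii) implies (ii). For $b\in S(1)$ we have
$$\|(\re b)^wu\|^2+\|(\im b)^wu\|^2=\big((|b|^2)^wu,u\big)+O(h^2)\|u\|^2.$$
We use this for $b$ and for $\chi p$, together with the Fefferman--Phong inequality \cite{FP}, $(|\chi p|^2-|b|^2)^w\ge-Ch^2$. It follows that (ii) implies (iii), also in the smooth version.

Suppose finally that (i) fails. Then there is a simple zero of $p$ near which the function $f$ of \eqref{nf} passes from positive to negative values as $t$ increases. Let $k$ be the least order of vanishing in $t$ of such a change of sign near that zero. It is odd, and we let it be attained at $(t_0,X_0)$.

If $k=1$, then $H_{\re p}\im p<0$ at a zero of $p$. Take $\chi=1$ near this point. There are unit vectors $u$ microlocalized there with $(\chi p)^wu=O(h^\infty)$ \cite{DSZ}. Computing the commutator of $(\chi p)^w$ with its adjoint gives $\|(\chi\bar p)^wu\|^2\gtrsim h$, so (ii) fails.

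Let $k\ge3$. For $X$ near $X_0$ the change of sign persists, and its order is at least $k$. It therefore occurs at the unique zero $T(X)$ of $\partial_t^{k-1}f$ near $t_0$, and $f$ is divisible by $(t-T(X))^k$. In particular $|\nabla_Xf(t,X_0)|\lesssim|t-t_0|^{k-1}$. Let $\varphi_{X_0}$ be the coherent state at $X_0$, let $\zeta$ be a cutoff near $t_0$, and put
$$u=\zeta(t)\exp\Big(h^{-1}\int_{t_0}^tf(s,X_0)\,ds\Big)\varphi_{X_0}.$$
This function is microlocalized at one point, and
$$\|Lu\|\lesssim\big(1+h^{-\frac12+\frac{k-1}{k+1}}\big)\|u\|\lesssim\|u\|,\qquad\|\partial_tu\|\sim h^{-\frac1{k+1}}\|u\|.$$
By \eqref{nf}, (ii) fails again. This proves Theorem~\ref{th1}. \hfill$\Box$

\section{Proof of Theorem~\ref{th2}}

Suppose that $w\lesssim M_r$, and keep the notation of Section~\ref{CZ}. Since $w\sim w(X_j)$ on $4B_j$, we have
$$\|(\tilde\chi_jw)^wu_j\|\lesssim w(X_j)\|\tilde\chi_j^wu_j\|+h\|u_j\|,\qquad w(X_j)\lesssim\inf_{4B_j}M_r.$$
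So \eqref{west} follows from \eqref{sum} and \eqref{cell}, and likewise in the smooth case. The converse requires quasimodes.

\begin{lemma}\label{quasi}
Consider an analytic family as in Lemma~\ref{local}, with $0\in\Omega$. There is $r_0$ such that, if $r\ge r_0$, $\chi=1$ near $0$ and $h$ is small, some unit vector $v$ satisfies
$$\|\chi^wv\|\ge1/2,\qquad\|(\chi p)^wv\|\lesssim M_r(0).$$
\end{lemma}

\begin{proof}
By compactness we may assume that $\omega$ is close to some $\omega_0$. If $p(0;\omega_0)\ne0$, a coherent state will do. Otherwise we use the normal form \eqref{nf}, with $d$ fixed as in the proof of Lemma~\ref{local}.

By the Noetherian property, there is $d'$ such that near the origin
$$|\partial_{t'}^{d'+1}f_{jk}|\lesssim\sum_{l\le d'}|\partial_{t'}^lf_{jk}|,\qquad j+k\le d.$$
Take $r_0=d+d'+1$. At $t'=t$, the function $\partial_{t'}^lf_{jk}$ is a linear combination of brackets $f_I$ of length $j+k+l+1$. If $h\Lambda\ge M_r(0)$ and $\Lambda$ is large, Lemma~\ref{poly}(a) therefore gives
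$$|f_{jk}(0,t',0)|\lesssim h\Lambda^{j+k+1},\qquad j+k\le d,\quad|t'|\le1/\Lambda.$$

Let $\sigma$ be the infimum of $\|(\chi p)^wv\|$ over the unit vectors with $\|\chi^wv\|\ge1/2$; it is bounded. Suppose that $\sigma/M_r(0)\to\infty$ along a sequence. Define $\Lambda$ by $h\Lambda=(\sigma M_r(0))^{1/2}$. Then $\Lambda\to\infty$, $h\Lambda=o(\sigma)$ and $\phi(0,0;\omega)\to0$.

Take $v$ from Proposition~\ref{key}(b) and put $u=\UU(t)\Lambda^{1/2}\zeta(\Lambda t)v$, where $\zeta\in C_0^\infty(-1,1)$ has norm $1$. Then $\|(hD_t+\phi^w)u\|=O(h\Lambda)$. Moreover $tu$ and $X^wu$ tend to $0$, hence so do $\phi^wu$ and $hD_tu$.

If $\chi_1$ has small support and equals $1$ near $0$, it follows that $\chi_1^wu-u\to0$ and $\|(\chi p)^w\chi_1^wu\|=O(h\Lambda)=o(\sigma)$. This contradicts the definition of $\sigma$.
\end{proof}

Assume now \eqref{west}. Let $X_0$ vary in a compact subset of $\Omega_0$, near which $\chi=1$. If $h/\rho(X_0)^2$ is bounded below, then $w(X_0)\lesssim h\le M_r(X_0)$.

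Otherwise, apply Lemma~\ref{quasi} to the symbols \eqref{fam} centered at $X_0$. The integer $r_0$ depends only on their germs at $Z=0$, so it can be fixed for all centers in $\overline{\Omega_0}$. We obtain $u=\tilde\chi_0^wv$ such that
\begin{equation}\label{qm}
\|v\|=1,\qquad\|u\|\sim1,\qquad\|(\chi p)^wu\|\lesssim M_r(X_0).
\end{equation}
Let $a\in S(1,g)$ be equal to $w(X_0)/w$ on $\supp\tilde\chi_0$. Then $w(X_0)\tilde\chi_0^w=a^w(\chi w)^w\tilde\chi_0^w+O(h)$. By \eqref{west} and \eqref{qm}, $w(X_0)\lesssim M_r(X_0)$. This proves Theorem~\ref{th2}. \hfill$\Box$

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $M_r$ be attached to $p-z$, and take $\chi=1$ on a large ball. By ellipticity at infinity,
$$\|(1-\chi)^wu\|+\|(\chi(p-z))^wu\|\lesssim\|(p^w-z)u\|+h\|u\|.$$
The lower bound follows from \eqref{west} with the constant weight $\inf M_r$.

For the upper bound we need, for each $X_0$, a unit vector with $\|(p^w-z)u\|\lesssim M_r(X_0)$. This is trivial for large $|X_0|$. For bounded $X_0$, we use \eqref{qm} when $h/\rho(X_0)^2$ is small, and the bound $\|(p^w-z)\varphi_{X_0}\|\lesssim\rho(X_0)^2$ otherwise.
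\end{proof}

\section{Proof of Proposition~\ref{key}}\label{s4}

We prove (a) by contradiction. Take a sequence of data $(f,h,\Lambda,u)$ for which $\|\partial_tu\|+\Lambda\|u\|=1$, while the three norms on the right of \eqref{keyest} tend to $0$. We omit the index of the sequence and pass to subsequences freely. All limits and all symbols $O$, $o$ refer to this sequence.

Since $\Lambda$ and $\|h^{-1}f^w\|$ are $O(1/h)$, we have $h\to0$. Choose $K\to\infty$ so slowly that $Kh\le1$ and $K\|u\|\to0$, and put $\theta=K^{-1/4}$.

\subsection{The scales in phase space and in time}

With $\nabla=\nabla_X$, define
\begin{gather*}
\nu=\big(f^2+|\nabla f|^4+K^2h^2\big)^{1/4},\\
\frac1{\ell_0}=1+\sum_{k=1}^d\Big(\frac{|\partial_t^kf|}{\nu^2}+\frac{|\partial_t^k\nabla f|}{\nu}\Big)^{1/k},\qquad\frac1\ell=\Lambda+\frac1{\ell_0}.
\end{gather*}
Evaluate $\nu$ and $\ell$ at a point $(t_0,X_0)\in\DD_4$, and put $\hat G(t,Z)=\nu^{-2}f(t_0+\ell t,X_0+\nu Z)$. For $|t|\le R$ and $|t_0+\ell t|\le4\delta$,
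\begin{equation}\label{Gb}
\partial_t^k\hat G\ \ (k\le d)\quad\text{and}\quad\ell^{-1}\partial_t^{d+1}\hat G\quad\text{are bounded in }S(\langle Z\rangle^2).
\end{equation}
For the values and gradients at $Z=0$, this follows from \eqref{H2} and Lemma~\ref{poly}(a). For the $Z$-derivatives of order at least two it is clear, since $\nu\lesssim1$.

The function $\hat G^2+|\nabla\hat G|^4+(Kh/\nu^2)^2$ equals $1$ at the origin. So there is a fixed $c_0>0$, small with respect to $\delta$, such that for $(t_0,X_0)\in\DD_2$
\begin{equation}\label{nondeg}
3/4\le\hat G^2+|\nabla\hat G|^4+(Kh/\nu^2)^2\le2\qquad\text{if }|t|,|Z|\le2c_0.
\end{equation}
On the corresponding box in $(t,X)$ we thus have $\nu(t,X)\sim\nu$, and $\ell(t,X)\gtrsim\ell$ by \eqref{Gb}. If $\ell(t,X)\ge\ell$, then \eqref{Gb} centered at $(t,X)$ gives the reverse inequality. So $\nu$ and $\ell$ vary by bounded factors on these boxes.

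Define a maximal function by
$$\Gamma^*(t,X)=\sup_{s>0}\Big(1+\frac s{\ell_0(t,X)}\Big)^{1/4}\Big(\frac1{2s}\int_{t-s}^{t+s}\Gamma(t',X)^{3/2}dt'\Big)^{2/3}.$$
By \eqref{H2} and Lemma~\ref{poly}(b), for each $X$ there is a set $\mathcal Z$ of $O(1)$ times such that $\ell_0(t,X)\gtrsim\dist(t,\mathcal Z)$. Lemma~\ref{hardy} then gives
\begin{equation}\label{Gstar}
\|\Gamma^*\|_{L^2(\DD_3)}\lesssim\|\Gamma\|\le1.
\end{equation}

\subsection{Selection of a box}

Let $\Gamma^\sharp$ be the sum of $\Gamma$ and of its convolution in $X$ with $h^{-N}e^{-|X|^2/8h}$. With $\RR$ as in \eqref{preq}, put
$$\Theta=|WLu|+K|Wu|+|\RR u|,$$
and let $\Theta^*$ be the Hardy--Littlewood maximal function of $\Theta$ in $t$. Then $\|\Gamma^\sharp\|\lesssim1$ and $\|\Theta^*\|\lesssim\|\Theta\|\to0$. Also $\|\Gamma\|_{L^2(\DD_1)}\gtrsim1$.

To $(t_0,X_0)\in\DD_2$ we attach $\eta=c_0\ell$, $J=[t_0-\eta,t_0+\eta]$ and $B=B(X_0,\theta\nu)$. Write $\av$ for averages. By the slow variation of $\nu$ and $\ell$ and by Fubini's theorem, the integral of $\av_{J\times B}\Gamma^2$ over $(t_0,X_0)\in\DD_2$ is bounded below. For the same reason, and by \eqref{Gstar}, the integral of
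$$\av_{2J\times2B}(\Gamma^\sharp)^2+\av_{2B}\Gamma^*(t_0,\cdot)^2+\|\Theta\|^{-2}\big(\av_{2J\times2B}\Theta^2+\av_{2B}\Theta^*(t_0,\cdot)^2\big)$$
is bounded above. We fix a point $(t_0,X_0)$ at which the second quantity is strictly less than a large fixed multiple of the first.

From now on $t$ is the rescaled time, so that the original time is $t_0+\eta t$. Putting $\NN=\|\Gamma\|_{L^2((-1,1)\times B)}>0$, we have
\begin{equation}\label{sel}
\begin{aligned}
\|\Gamma^\sharp\|_{L^2((-2,2)\times2B)}+\|\Gamma^*(0,\cdot)\|_{L^2(2B)}&=O(\NN),\\
\|\Theta\|_{L^2((-2,2)\times2B)}+\|\Theta^*(0,\cdot)\|_{L^2(2B)}&=o(\NN).
\end{aligned}
\end{equation}

Let $\chi$ be a cutoff equal to $1$ on $\frac32B$ and supported in $2B$, with $|\nabla\chi|\lesssim1/(\theta\nu)$. Define
$$\Phi=(\eta\NN)^{-1}\chi\,Wu,\qquad U=W^*\Phi.$$
A unitary change of variables implements $X=X_0+\nu Z$. From now on, symbols in $Z$ are quantized with the parameter $\hbar=h/\nu^2\le1/K$. Put
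$$\lambda=\eta/\hbar,\qquad G(t,Z)=\nu^{-2}f(t_0+\eta t,X_0+\nu Z),\qquad Q(t)=\lambda\big(\psi\,G(t)\big)^w.$$
Here $\psi\ge0$ is a fixed cutoff equal to $1$ near $Z=0$, whose support is small in terms of $c_0$, $\delta$ and the bounds on $f$. Note that $\eta L=\partial_t-\lambda G^w$, and that the remainders of the symbolic calculus involving $Q$ are $O(\lambda\hbar)=O(\eta)$.

The ball $2B=\{|Z|\le2\theta\}$ shrinks to the origin. So \eqref{pseudoloc} gives, for any $\Psi$ supported in $2B$,
\begin{equation}\label{conc1}
\|\alpha^wW^*\Psi\|\lesssim\hbar\|\Psi\|
\end{equation}
if $\alpha$ is bounded in $S(\langle Z\rangle^2)$ and vanishes on a fixed neighborhood of $0$. If $\alpha$ is bounded in $S(1)$, we split $\alpha-\alpha(0)$ into a small symbol and one that vanishes near $0$. We get, for every $\eps>0$ and far enough in the sequence,
\begin{equation}\label{conc2}
\|(\alpha^w-\alpha(0))W^*\Psi\|\le\eps\|W^*\Psi\|+C_\eps\hbar\|\Psi\|.
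\end{equation}

We may assume that $\eta$ and $\Lambda\eta$, which are at most $1$, both converge. Primes denote $t$-derivatives.

\begin{lemma}\label{box}
We have
\begin{gather}
\|\Phi'\|_{L^2(-2,2)}=O(1),\qquad\liminf\big(\|U'\|_{L^2(-1,1)}+\Lambda\eta\|U\|_{L^2(-1,1)}\big)\ge1,\label{b1}\\
K\eta\big(\|\Phi(0)\|+\|\Phi\|_{L^2(-2,2)}\big)\to0,\qquad\|U'-QU\|_{L^2(-2,2)}\to0,\label{b2}\\
\|\Phi(t)-\Phi(0)\|\le C\langle t\rangle^{3/4},\qquad t\in\rr.\label{b3}
\end{gather}
If $\Lambda\eta\to0$, then $\Lambda\eta\|\Phi(0)\|\to0$. If $\eta\to0$, then locally uniformly in $t$
\begin{equation}\label{b4}
\eta\|\Phi(t)\|\to0,\qquad\int_0^t(U'-QU)\,dt'\to0.
\end{equation}
\end{lemma}

\begin{proof}
We have $|\Phi'|+\Lambda\eta|\Phi|\le\Gamma/\NN$ and $K\eta|\Phi|\le\Theta/\NN$. With \eqref{sel}, this gives the first parts of \eqref{b1} and \eqref{b2}.

Recall that $WU=\Pi\Phi$ and $\Pi Wu=Wu$, where $\Pi=WW^*$. By \eqref{kernel}, the function $|WU'|+\Lambda\eta|WU|$ differs on $B$ from $\Gamma/\NN$ by $O(e^{-c\theta^2/\hbar})\Gamma^\sharp/\NN$. Since $\theta^2/\hbar\ge K^{1/2}$, the second part of \eqref{b1} follows.

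Suppose that $\Lambda\eta\to0$. Then $\ell_0\lesssim\eta$ at $t=0$ on $2B$, so that for $R\ge1$
$$\frac1{2R}\int_{-R}^R\big(|\Phi'|+\Lambda\eta|\Phi|\big)(t,X)\,dt\lesssim R^{-1/4}\,\Gamma^*(0,X)/\NN.$$
This gives \eqref{b3}. It also gives $\Lambda\eta\|\Phi(0)\|\lesssim R^{-1/4}+\Lambda\eta R^{3/4}$ for every $R\ge1$, hence $\Lambda\eta\|\Phi(0)\|\to0$.

If instead $\Lambda\eta\gtrsim1$, then \eqref{b3} follows from H\"older's inequality:
$$|\Phi(t,X)|\le\int_t^{t+1}(|\Phi|+|\Phi'|)\,dt'\lesssim\langle t\rangle^{2/3}\,\Gamma^*(0,X)/\NN.$$

Finally, by \eqref{comm},
$$U'-QU=\NN^{-1}W^*\big(\chi WLu+i(H_f\chi)Wu+\chi\RR u\big)-\eta\RR^*\Phi+\lambda\big((1-\psi)G\big)^wU.$$
For bounded $t$, \eqref{Gb} gives $|H_f\chi|\lesssim1/\theta\le K$. So the function to which $W^*$ is applied is $O(\Theta)$ and is supported in $2B$. The last two terms are $O(\eta\|\Phi(t)\|)$, by \eqref{conc1}. The remaining assertions now follow from \eqref{sel} and \eqref{b3}.
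\end{proof}

\subsection{The time derivative tends to zero}\label{s43}

We claim that
\begin{equation}\label{claim}
\|U'\|_{L^2(-1,1)}\to0.
\end{equation}
If $K\hbar\ge1/2$, then $\lambda\le2K\eta$, and \eqref{claim} follows from \eqref{b2}. We assume from now on that $K\hbar\le1/2$. By \eqref{nondeg},
\begin{equation}\label{nd2}
G^2+|\nabla G|^4\ge1/2\qquad\text{near }\supp\psi,\text{ for }|t|\le2.
\end{equation}

Fix such a $t$. Near a zero of $G(t,\cdot)$, Taylor's formula writes $\partial_tG$ as a multiple of $G$ plus the value of $\partial_tG$ at a point where $G=0$. That value is non-negative by \eqref{H1}. By a partition of unity there is a real $\gamma$, bounded in $S(1)$, such that $\psi(\partial_tG+\gamma G)\ge0$. The sharp G\aa rding inequality gives
$$(Q'V,V)\ge-C\|QV\|\|V\|-C\|V\|^2.$$
For a function $V(t)$ and a real $\zeta\in C_0^\infty(-2,2)$ we have
$$\|\zeta(V'-QV)\|^2=\|\zeta V'\|^2+\|\zeta QV\|^2+\int\big((\zeta^2Q)'V,V\big)dt.$$
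We deduce the energy estimate
\begin{equation}\label{energy}
\|V'\|_{L^2(-1,1)}\lesssim\|V'-QV\|_{L^2(-2,2)}+\|V\|_{L^2(-2,2)}.
\end{equation}
If $\eta$ has a positive limit, \eqref{energy} and \eqref{b2} prove \eqref{claim}. So we may assume that $\eta\to0$.

By \eqref{Gb} we may also assume that $G(\cdot,0)$ and $\nabla G(\cdot,0)$ converge in $C^d_{\rm loc}(\rr)$ to polynomials, and that $\lambda\to\lambda_\infty\in[0,\infty]$. Let $g=\lim G(\cdot,0)$.

Call a sequence of times $t_1\to t_*\in(-2,2)$ \emph{regular} if $Q(t_1)U(t_1)$ is bounded, and if $g(t_*)\ne0$ unless $g\equiv0$. Since $QU$ is bounded in $L^2(-2,2)$, a diagonal extraction provides regular sequences for a dense set of limits $t_*$.

\begin{lemma}\label{rigid}
For every regular sequence $t_1$ there are vectors $v$ such that
$$\|U(t_1)-v\|\to0,\qquad\sup_{|t|\le2}\|Q(t)v\|\to0.$$
\end{lemma}

The vectors $U(t_1)$ and $v$ need not be bounded. Before proving the lemma, we deduce \eqref{claim} from it. Let $t_1,t_2$ be regular, with vectors $v_1,v_2$. Then $e=v_2-v_1$ is bounded, and so is $U-v_1$ on $[-2,2]$. Therefore
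\begin{align*}
\|e\|^2+o(1)&=\big(U(t_2)-U(t_1),e\big)\\
&=\int_{t_1}^{t_2}\big[(U'-QU,e)+(U-v_1,Qe)+(Qv_1,e)\big]dt\to0.
\end{align*}
The functions $U-v_1$ are equicontinuous by \eqref{b1}, so they tend to $0$ uniformly on $[-2,2]$. Now \eqref{energy}, applied to $V=U-v_1$, gives \eqref{claim}.

\medskip

The proof of Lemma~\ref{rigid} has three cases.

\smallskip
\emph{Case I: $\lambda_\infty<\infty$ and $\lambda_\infty g\equiv0$.} By \eqref{conc2} and \eqref{b3}, $Q(t)(U(t)-U(0))\to0$. By \eqref{Gb} and \eqref{b4}, $Q(t)U(0)=\sum_{k\le d}t^ke_k+o(1)$ for some vectors $e_k$. Hence, locally uniformly,
$$U(t)-U(0)=\sum_{k\le d}\frac{t^{k+1}}{k+1}e_k+o(1).$$
Using \eqref{b3} on $[-R,R]$, we get $\limsup\|e_k\|\lesssim R^{-1/4}$ for all $R\ge1$. So $e_k\to0$, and we take $v=U(0)$.

\smallskip
\emph{Case II: $\lambda_\infty>0$ and $g\not\equiv0$.} By \eqref{conc2}, \eqref{b4} and $g(t_*)\ne0$, the norms $\lambda\|U(t_1)\|$ are bounded. If $\lambda_\infty=\infty$, then $U(t_1)\to0$.

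If $\lambda_\infty<\infty$, then $U$ is locally bounded and $QU=\lambda_\infty gU+o(1)$. By \eqref{b4},
$$U(t)=\exp\Big(\lambda_\infty\int_{t_*}^tg\Big)U(t_1)+o(1).$$
The polynomial $g$ never passes from positive to negative values. So the factor grows at least exponentially, as $t\to+\infty$ or as $t\to-\infty$. By \eqref{b3}, $U(t_1)\to0$ again. We take $v=0$.

\smallskip
\emph{Case III: $\lambda_\infty=\infty$ and $g\equiv0$.} This case occupies the next two subsections. We translate time so that $t_1=0$. Then \eqref{b3} and \eqref{b4} still hold, and $U'$ is bounded in $L^2(-\eps_0,\eps_0)$ for some fixed $\eps_0>0$.

\subsection{Reduction to equations in two variables}\label{s44}

We have $G(0,0)\to0$, and $|\nabla G(0,0)|\ge1/2$ by \eqref{nd2}. After a symplectic rotation we may write $Z=(x_1,\xi_1,Y)$, with $\partial_{\xi_1}G(0,Z)\ge1/4$ on a fixed ball containing $\supp\psi$. On this ball the zero set of $G(0,\cdot)$ is a graph $\xi_1=-\mu(x_1,Y)$, with $\mu(0)\to0$. By Taylor's formula, on $\supp\psi$,
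\begin{equation}\label{div}
G(t,Z)=\tilde a(t,Z)(\xi_1+\mu)+b(t,x_1,Y),\qquad b=G|_{\xi_1=-\mu}.
\end{equation}
The function $G(0,\cdot)$ takes both signs near every point of the graph. So \eqref{H1} gives
$$t\,b(t,x_1,Y)\ge0,\qquad b(0,\cdot)=0.$$
We extend $\mu$ and $b$ by means of non-negative cutoffs. Then
\begin{equation}\label{ADC}
\begin{gathered}
Q(t)=A(t)D+\psi^wC(t)+O(\eta),\\
A=(\psi\tilde a)^w,\qquad D=\lambda(\xi_1+\mu)^w,\qquad C=\lambda b^w.
\end{gathered}
\end{equation}
Here and below, estimates are locally uniform in $t$.

Let $\kappa_{x_1}$ and $\UU(x_1)$ be the flow and the propagator of $\mu$, with $x_1$ in the role of time. Let $\TT$ be the isometry into $L^2(dy\,dY)$ obtained by applying first $\UU^*$, then the wave packet transform in the variables other than $x_1$, and then the dilation $x_1=\eta y$. We write $\Pi=\TT\TT^*$, which acts in $Y$ only. By Section~\ref{wick},
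\begin{equation}\label{T}
\TT D=D_y\TT,\qquad C(t)=\TT^*c(t)\TT+O(\eta),\qquad c(t,y,Y)=\lambda\,b(t,\eta y,\kappa_{\eta y}Y).
\end{equation}
We measure the size of $c$ by
$$m(y,Y)=\eta+\iint_{[-1,1]^2}|c(t,y+s,Y)|\,dt\,ds,\qquad\beta=\frac m{1+m},$$
and we put $\VV_\sigma=\{(y,Y):|\eta y|+|Y|\le\sigma\}$. The function $c$ has two properties.

\smallskip
\emph{It varies slowly in $Y$.} For fixed $(t,y)$, it has constant sign and $|\nabla_Y^2c|\lesssim\lambda$. Hence $|\nabla_Yc|^2\lesssim\lambda|c|$. With $\Delta=\hbar^{-1/2}|Y-Y'|$, this gives
\begin{equation}\label{glaeser}
|c(t,y,Y')-c(t,y,Y)|\lesssim\big(\eta|c(t,y,Y)|\big)^{1/2}\Delta+\eta\Delta^2.
\end{equation}
Consequently $|c|+\eta$, $m$ and $\beta$ change by a factor $O(\langle\Delta\rangle^2)$ between $Y$ and $Y'$.

\smallskip
\emph{It is almost a polynomial in $(t,y)$.} Let $(y,Y)\in\VV_{\sigma_0}$, with $\sigma_0$ small and fixed. The curve $x_1\mapsto(x_1,-\mu,\kappa_{x_1}Y)$ is a bicharacteristic of $G(0,\cdot)$, that is, of $f$ frozen at one time. Along it, $x_1$ has speed $\partial_{\xi_1}G\sim1$ and bounded higher derivatives. So the Hamiltonian time from $x_1=\eta y$ to $x_1=\eta(y+s)$ is $\eta(\gamma_0s+O(\eta))$, in $C^d_{\rm loc}$ with respect to $s$, for a constant $\gamma_0\sim1$.

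Now $c$ is the restriction of $\eta h^{-1}f$ to this curve, and the $f_{jk}$ are the derivatives of $f$ with respect to time and to Hamiltonian time. By \eqref{H3} and Lemma~\ref{poly}(a), there is a polynomial $P$ of degree at most $d$ such that
\begin{equation}\label{cpoly}
\|c(\cdot,y+\cdot,Y)-P\|_{C^d([-R,R]^2)}\le C_R\,\eta\,(\eta+\|P\|).
\end{equation}
This holds for each $R$, far enough in the sequence. It follows that $m(y,Y)\sim\eta+\|P\|$, and that
\begin{equation}\label{cm}
\|c(\cdot,y+\cdot,Y)\|_{C^d([-R,R]^2)}+\sup_{|s|\le R}m(y+s,Y)\le C_R\,m(y,Y).
\end{equation}

\smallskip
We now derive the equation satisfied by $F=\TT U$, and we put $E=F(0)$. The limit
$$a(t)=\lim\tilde a(t,0)=\lim\partial_{\xi_1}G(t,0)$$
is a polynomial with $a(0)>0$. Split $\psi\tilde a-a(t)$ into a small symbol and a symbol $\alpha$ vanishing near $0$. We have $\alpha^wD=\lambda(\alpha(\xi_1+\mu))^w+O(\eta)$. So \eqref{conc1} and \eqref{b4} give, for every $\eps>0$,
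$$\|(A(t)-a(t))DU(0)\|\le\eps\|DU(0)\|+o(1).$$
Since $A(0)DU(0)=Q(0)U(0)+o(1)$ is bounded, it follows that
\begin{equation}\label{DE}
\|D_yE\|=\|DU(0)\|=O(1),\qquad(A(t)-a(t))DU(0)\to0.
\end{equation}
Next, $(A(t)-a(t))(U(t)-U(0))\to0$ by \eqref{conc2} and \eqref{b3}. Also $[A,D]=O(\eta)$, and $(1-\psi^w)CU\to0$ by \eqref{conc1}. Combining these facts with \eqref{b4}, \eqref{ADC} and \eqref{T}, we obtain
\begin{equation}\label{eqF}
(\partial_t-a(t)D_y-c)F=e_0+\partial_te_1+D_ye_2+[\Pi,c]F,
\end{equation}
where $\|e_j(t)\|\to0$ locally uniformly in $t$.

To estimate the commutator we use \eqref{kernel}, \eqref{glaeser}, \eqref{cm} and the inequality $m^{1/2}/(1+m)\le\beta^{1/2}$. They give
\begin{equation}\label{commF}
\Big\|\frac{[\Pi,c]F(t)}{1+m}\Big\|^2_{L^2(\VV_{\sigma_0})}\lesssim\eta\|\beta^{1/2}F(t)\|^2\le\eta\|F(t)\|\,\|\beta F(t)\|=o(1)\big(1+\|\beta E\|\big).
\end{equation}
Finally, \eqref{conc1}, Egorov's theorem and \eqref{pseudoloc} show that for every fixed $\sigma>0$
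\begin{equation}\label{out}
\|E\|_{L^2(\VV_\sigma^c)}\lesssim\hbar\|\Phi(0)\|=o(1/\lambda).
\end{equation}

\subsection{Passing to the limit}\label{s45}

For $(y,Y)\in\VV_{\sigma_0}$ and a smooth scalar function $H(t,s)$, define
\begin{align*}
\mathcal A(H)&=\int_{-1}^1|H(0,s)-H(0,0)|^2ds+\beta(y,Y)^2|H(0,0)|^2,\\
\mathcal B_R(H)&=\int_{-R}^R\Big(|\partial_sH(0,s)|^2+\int_{-\eps_0}^{\eps_0}|\partial_tH|^2dt+\int_{-R}^R\frac{|H(t,s)-H(0,s)|^2}{\langle t\rangle^3}dt\Big)\frac{ds}{\langle s\rangle^2},\\
\mathcal E_R(H)&=\frac{\|(\partial_t-aD_s-c(t,y+s,Y))H\|^2_{H^{-1}((-R,R)^2)}}{(1+m(y,Y))^2}+\eta^2|H(0,0)|^2.
\end{align*}

\begin{lemma}\label{model}
For every $\eps>0$ there is $R$ such that, far enough in the sequence,
$$\mathcal A(H)\le\eps\,\mathcal B_R(H)+R\,\mathcal E_R(H)$$
for all $(y,Y)\in\VV_{1/R}$ and all $H$. The number $R$ can be taken arbitrarily large.
\end{lemma}

\begin{proof}
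Suppose not. Along a subsequence we then find $R\to\infty$, points with $(\eta y,Y)\to0$, and functions $H$ such that
$$\mathcal A(H)=1,\qquad\mathcal B_R(H)\le1/\eps,\qquad\mathcal E_R(H)\to0.$$
Write $m$ and $\beta$ for their values at $(y,Y)$. We may assume that $\beta\to\beta_\infty\in[0,1]$ and $\beta H(0,0)\to\alpha\in\cc$. By \eqref{cpoly}, we may also assume that $c(t,y+s,Y)/m$ converges locally uniformly to a real polynomial $\bar c(t,s)$. We have $\bar c(0,\cdot)=0$. If $\bar c=0$, then $m/\eta\to1$.

Fix $s,\zeta\in\rr$. Consider the point of the bicharacteristic with $x_1=\eta(y+s)$, and increase its coordinate $\xi_1$ by $\zeta m/\lambda$. Since $g\equiv0$, we have $m/\lambda\to0$, so the new point tends to $0$. By \eqref{div}, the value of $\lambda G(t,\cdot)/m$ there tends to $a(t)\zeta+\bar c(t,s)$. Thus
\begin{equation}\label{psilim}
t\mapsto a(t)\zeta+\bar c(t,s)\quad\text{never passes from positive to negative values.}
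\end{equation}

By the bound on $\mathcal B_R$, we may assume that $H-H(0,0)$ converges weakly in $L^2_{\rm loc}(\rr^2)$ to a function $H_\infty$. We may also assume that the restrictions to $t=0$ converge locally uniformly; their limit is the trace of $H_\infty$. We have
\begin{equation}\label{norma}
\mathcal B_\infty(H_\infty)<\infty,\qquad H_\infty(0,0)=0,\qquad\int_{-1}^1|H_\infty(0,s)|^2ds+|\alpha|^2=1.
\end{equation}
In particular the $L^2$ norms of $H_\infty$ on large squares grow polynomially. The equation passes to the limit:
$$(1-\beta_\infty)(\partial_t-aD_s)H_\infty=\bar c\,(\beta_\infty H_\infty+\alpha).$$

Suppose that $\beta_\infty>0$. Then $\bar c\ne0$, and $\beta_\infty H_\infty+\alpha=0$. This is clear if $\beta_\infty=1$, and otherwise it follows from \eqref{psilim} and Lemma~\ref{liouville}(b). Evaluating at the origin gives $\alpha=0$, hence $H_\infty=0$. This contradicts \eqref{norma}.

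Suppose that $\beta_\infty=0$. By Lemma~\ref{liouville}(a), $H_\infty$ is a polynomial. Since $\mathcal B_\infty(H_\infty)<\infty$, it does not depend on $t$. At $t=0$ the equation gives $\partial_sH_\infty=0$. So $H_\infty=0$ and $\alpha\bar c=0$. If $\bar c\ne0$, then $\alpha=0$. If $\bar c=0$, then $\alpha=\lim\eta H(0,0)=0$. Again \eqref{norma} is contradicted.
\end{proof}

Apply Lemma~\ref{model} to $H(t,s)=F(t,y+s,Y)$ and integrate over $\VV_{1/R}$. By \eqref{b1}, \eqref{b3} and \eqref{DE}, the integral of $\mathcal B_R$ is bounded independently of $R$. By \eqref{b4}, \eqref{cm}, \eqref{eqF} and \eqref{commF}, the integral of $\mathcal E_R$ is $o(1)(1+\|\beta E\|)$. Outside $\VV_{1/R}$ we use \eqref{out}. Since $\eps$ is arbitrary, we conclude that
\begin{equation}\label{concl}
\int_{-1}^1\|E(\cdot+s,\cdot)-E\|^2ds+\|\beta E\|^2\to0.
\end{equation}

Let $\zeta\in C_0^\infty(-1,1)$ have integral $1$. Put
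$$\tilde E=\zeta*_y\big((1-\beta)E\big),\qquad v=\TT^*\tilde E.$$
By \eqref{concl}, $\tilde E-E\to0$ and $D_y\tilde E\to0$. Hence $v-U(0)\to0$ and $Dv\to0$.

We have $m(1-\beta)=\beta$, and $|c|\lesssim\lambda$ everywhere. So \eqref{glaeser}, \eqref{cm} and \eqref{out} give, for $|t|\le4$,
$$\|c(t)\Pi\tilde E\|\lesssim\|(|c(t)|+\eta)\tilde E\|\lesssim\|\beta E\|+o(1)\to0.$$
By \eqref{ADC} and \eqref{T}, $Q(t)v\to0$ uniformly for $|t|\le4$. This ends the proof of Lemma~\ref{rigid}, and therefore of \eqref{claim}.

\subsection{End of the proof of part (a)}

By \eqref{b1} and \eqref{claim}, $\Lambda\eta\|U\|_{L^2(-1,1)}\gtrsim1$. Lemma~\ref{box} then excludes $\Lambda\eta\to0$. So $\Lambda\eta\sim1$, and $\|U(t)\|\gtrsim1$ on $[-1,1]$ (before any translation of time). By \eqref{b2}, $K\eta\to0$.

If $f_I$ contains $j$ factors $f$, then $\eta^{|I|}h^{-1}f_I=\lambda\eta^{j-1}G_I$, where $G_I$ is the same bracket formed with $G$. We shall find points at which
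\begin{equation}\label{small}
\lambda\eta^{j-1}G_I\to0\qquad\text{for all }|I|\le r.
\end{equation}
By \eqref{Lam} this implies $\Lambda\eta\to0$, which is the desired contradiction.

If $K\hbar\ge1/2$, then $\lambda\le2K\eta\to0$. In this situation, and in Case I, \eqref{small} holds at $Z=0$ by \eqref{Gb}. Case II cannot occur, since there $U(t_1)\to0$ for every regular sequence.

In Case III, choose a regular sequence in $(-1,1)$, so that $\|E\|\gtrsim1$. By \eqref{out} and \eqref{concl}, there are points $(y_0,Y_0)$ with $(\eta y_0,Y_0)\to0$ and $m(y_0,Y_0)\to0$. The coordinates $(x_1,\xi_1+\mu,\kappa_{x_1}^{-1}Y)$ are symplectic. Write them as
$$\big(\eta(y_0+s),\ \zeta/\lambda,\ Y_0+\hbar^{1/2}Y'\big).$$
The quantities in \eqref{small} are then the brackets formed with $\lambda G=\tilde a\,\zeta+c$ in the variables $(s,\zeta,Y')$.

In these variables $\tilde a\to a(t)$ in $C^d_{\rm loc}$. By \eqref{glaeser} and \eqref{cm}, $c\to0$ in $C^d_{\rm loc}$ with respect to $(t,s)$, for each fixed $Y'$. The derivatives of $c$ of order at least two in $Y'$ are $O(\eta)$. Hence $c\to0$ in $C^d_{\rm loc}$ with respect to all variables. So $\lambda G\to a(t)\zeta$ in $C^d_{\rm loc}$, and all the brackets of this limit vanish at $\zeta=0$. This proves \eqref{small} and part (a).

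\subsection{Proof of part (b)}

Put $\eta=1/\Lambda$. Let $\nu$ be the maximum of $|\nabla f(t,0)|$ for $|t|\le\eta$, attained at $t'$. By \eqref{H3} and Lemma~\ref{poly}(a),
\begin{equation}\label{along}
\big|f\big(t,\exp(sH_{f(t')})0\big)\big|\le C_R\,h\Lambda\qquad\text{for }|t|\le\eta,\ |s|\le R\eta.
\end{equation}
Let $\lambda=\eta\nu^2/h$. If $\lambda$ is bounded along a subsequence, the coherent state $v=\varphi_0$ will do, because
$$\|f(t)^w\varphi_0\|\lesssim h\Lambda+h^{1/2}\nu+h=O(h\Lambda).$$

Otherwise $\lambda\to\infty$. Put $\hbar=h/\nu^2$ and $G(t,Z)=\nu^{-2}f(\eta t,\nu Z)$ for $|t|\le1$. This symbol is bounded in $S(\langle Z\rangle^2)$, with $G(t,0)=O(1/\lambda)$ and $|\nabla G(t'/\eta,0)|=1$. These properties and \eqref{H1} are all that was used for \eqref{div}--\eqref{glaeser}, with $t'/\eta$ in the role of the time $0$.

The bicharacteristic with $Y=0$ starts at distance $|\mu(0)|=O(1/\lambda)$ from the origin. So \eqref{along} gives $c(t,y,0)=O(1)$ for $|t|,|y|\le1$. Let
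$$v_1=\eta^{-1/2}\zeta(x_1/\eta)\,\UU(x_1)\varphi_0,$$
where $\zeta\in C_0^\infty(-1,1)$ has norm $1$, and $\varphi_0$ is the coherent state in the remaining variables. Then $Dv_1=O(1)$, and $C(t)v_1=O(1)$ by \eqref{T} and \eqref{glaeser}. Hence $Q(t)v_1=O(1)$.

The vectors $x_1v_1$, $Y^wv_1$ and $(\xi_1+\mu)^wv_1$ tend to $0$, hence so does $Z^wv_1$. Take a cutoff $\psi_0$ equal to $1$ near $0$, with $\psi=1$ on its support. Then $\|\psi_0^wv_1\|\to1$, $Z^w\psi_0^wv_1\to0$, and
$$\lambda G(t)^w\psi_0^wv_1=\psi_0^wQ(t)v_1+O(\eta)=O(1).$$
Since $\lambda G=f/(h\Lambda)$, normalizing $\psi_0^wv_1$ gives the required vector. This ends the proof of Proposition~\ref{key}. \hfill$\Box$

\section{Appendix}

\subsection{Wick calculus}\label{wick}

We refer to \cite{LeB,Ta,Zw} for the following standard facts. For $X=(x,\xi)\in\rr^{2N}$, put
$$\varphi_X(y)=(\pi h)^{-N/4}e^{i(y-x/2)\cdot\xi/h}e^{-|y-x|^2/2h},\qquad Wu(X)=(2\pi h)^{-N/2}(u,\varphi_X).$$
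Then $W$ is an isometry from $L^2(\rr^N)$ into $L^2(\rr^{2N})$. The kernel of $\Pi=WW^*$ satisfies
\begin{equation}\label{kernel}
|\Pi(X,X')|=(2\pi h)^{-N}e^{-|X-X'|^2/4h}.
\end{equation}
For $a\in S(1)$, the Wick quantization $W^*aW$ equals $a^w+O(h)$. If a set $B$ lies at a fixed positive distance from $\supp a$, then
\begin{equation}\label{pseudoloc}
\|a^wW^*1_B\|+\|1_BWa^w\|=O(h^\infty).
\end{equation}
The same holds for $a\in S(\langle X\rangle^2)$ if $B$ is bounded.

For real $f\in S(1)$, we have
\begin{equation}\label{preq}
h^{-1}Wf^w=\big(-iH_f+h^{-1}(f-\tfrac12X\cdot\nabla f)\big)W+\RR,\qquad\|\RR\|=O(1).
\end{equation}
For affine $f$ this is an identity with $\RR=0$. In general, $\RR u(X)=(2\pi h)^{-N/2}(u,h^{-1}r_X^w\varphi_X)$, where $r_X$ is the second order Taylor remainder of $f$ at $X$. After translation and dilation, the functions $h^{-1}r_X^w\varphi_X$ are bounded in $\mathcal S$. So Schur's test bounds $\RR\RR^*$.

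The first order operator in \eqref{preq} is symmetric. Using \eqref{preq} and its adjoint, we get, for $\chi\in C_0^\infty(\rr^{2N})$,
\begin{equation}\label{comm}
LW^*\chi Wu=W^*\big(\chi WLu+i(H_f\chi)Wu+\chi\RR u\big)-\RR^*\chi Wu.
\end{equation}

Finally, let $\phi(t,X)$ be real and bounded in $C_0^\infty$. Its \emph{flow} $\kappa_t$ is that of $H_{\phi(t)}$, with $\kappa_0=\mathrm{Id}$. Its \emph{propagator} is the unitary solution of $hD_t\UU+\phi(t)^w\UU=0$, $\UU(0)=\mathrm{Id}$. Egorov's theorem \cite[Chapter 11]{Zw} states that $\UU(t)^*a^w\UU(t)=(a\circ\kappa_t)^w+O(h)$ for $a\in S(1)$, and that $\UU(t)$ transports microsupports by $\kappa_t$ modulo $O(h^\infty)$. Also $\UU(t)^*X^w\UU(t)=X^w+O(|t|)$. All these estimates are uniform on bounded sets of symbols.

\subsection{Some technical lemmas}

We write $\|P\|$ for a fixed norm on the polynomials of degree at most $d$.

\begin{lemma}\label{poly}
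Let $\phi$ be real and smooth on a convex set of bounded diameter. Put $S=h+\sum_{|\alpha|\le d}|\partial^\alpha\phi|$, and assume that $\sum_{|\alpha|=d+1}|\partial^\alpha\phi|\le C_0S$.
\begin{enumerate}
\item[(a)] Let $0<\eta\le1$, and let $P$ be the Taylor polynomial of degree $d$ at $0$ of $\phi_\eta(z)=\phi(z_0+\eta z)$. On the part of $\{|z|\le R\}$ where $\phi_\eta$ is defined,
$$\|\phi_\eta-P\|_{C^{d+1}}\le C_R\,\eta\,(h+\|P\|).$$
\item[(b)] In one variable, there is a set $\mathcal Z$ of at most $C$ points such that
$$|\phi^{(k)}(t)|\le C\,(h+|\phi(t)|)\dist(t,\mathcal Z)^{-k},\qquad1\le k\le d.$$
\end{enumerate}
The constants do not depend on $\phi$, $h$, $z_0$ or $\eta$.
\end{lemma}

\begin{proof}
We have $|\nabla S|\lesssim S$ almost everywhere, so all values of $S$ are comparable. The derivatives of $\phi_\eta$ of order $d+1$ are therefore $O(\eta^{d+1}S(z_0))$. Since $\eta^dS(z_0)\lesssim h+\|P\|$, part (a) follows.

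For (b), divide the interval into $O(1)$ pieces, on each of which either $S\lesssim h$, or $|\phi^{(l)}|\sim S$ for some $l\le d$. Put the endpoints of the pieces in $\mathcal Z$. The first alternative is trivial. In the second, add to $\mathcal Z$ the zeros of $\phi,\dots,\phi^{(l-1)}$; by Rolle's theorem there are at most $d^2$ of them.

It suffices to show that $|\phi^{(j+1)}|\lesssim|\phi^{(j)}|/\dist(\cdot,\mathcal Z)$ for $j\le l$. This is clear for $j=l$. Assume it for some $j\ge1$. Then $|\phi^{(j)}|\sim|\phi^{(j)}(t)|$ within distance $\frac12\dist(t,\mathcal Z)$ of $t$, and both $\phi^{(j)}$ and $\phi^{(j-1)}$ have constant sign there. Moving in the direction in which $|\phi^{(j-1)}|$ decreases, we get $|\phi^{(j-1)}(t)|\gtrsim\dist(t,\mathcal Z)|\phi^{(j)}(t)|$.
\end{proof}

\begin{lemma}\label{hardy}
Let $\mathcal Z\subset\rr$ be finite and non-empty. Let $\ell_0$ be a positive function on an interval $I$, with $\ell_0(t)\ge c\dist(t,\mathcal Z)$. For $\Gamma\ge0$ on $\rr$, the function
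$$\Gamma^*(t)=\sup_{s>0}\Big(1+\frac s{\ell_0(t)}\Big)^{1/4}\Big(\frac1{2s}\int_{t-s}^{t+s}\Gamma^{3/2}\Big)^{2/3}$$
satisfies $\|\Gamma^*\|_{L^2(I)}\le C\|\Gamma\|_{L^2(\rr)}$, where $C$ depends only on $c$ and $\#\mathcal Z$.
\end{lemma}

\begin{proof}
Let $\mathcal M^{3/2}$ be the uncentered maximal function of $\Gamma^{3/2}$, so that $\|\mathcal M\|\lesssim\|\Gamma\|$. Suppose that $2^k\ell_0(t)\le s<2^{k+1}\ell_0(t)$, and let $z\in\mathcal Z$ be nearest to $t$. Then $[t-s,t+s]$ contains $t+c2^k(t-z)$. Hence
$$\Gamma^*(t)\lesssim\mathcal M(t)+\sum_{z\in\mathcal Z}\sum_{k\ge0}2^{k/4}\mathcal M\big(t+c2^k(t-z)\big).$$
The term of index $k$ has norm $2^{k/4}(1+c2^k)^{-1/2}\|\mathcal M\|$, so the series converges.
\end{proof}

\begin{lemma}\label{liouville}
Let $a(t)$ and $c(t,s)$ be real polynomials with $a(0)>0$ and $c(0,\cdot)=0$. Assume that, for all $s,\zeta\in\rr$, the function $t\mapsto a(t)\zeta+c(t,s)$ never passes from positive to negative values. Let $H$ be a function on $\rr^2$ whose $L^2$ norm on $[-R,R]^2$ grows at most polynomially in $R$.
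\begin{enumerate}
\item[(a)] If $(\partial_t-aD_s)H$ is a polynomial, then $H$ is a polynomial.
\item[(b)] If $c\ne0$ and $(\partial_t-aD_s)H=cH$, then $H=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Letting $\zeta\to\pm\infty$ shows that $a\ge0$. The hypothesis then implies that $V=c/a$ is non-decreasing in $t$ on $\{a>0\}$. In particular $V$ is locally bounded. The function $x=\int_0^ta$ is a homeomorphism of $\rr$. We put $z=x+is$ and make two observations.

First, for any polynomial $P$, the equation $(\partial_t-aD_s)\phi=P$ has a polynomial solution. It is the finite sum $\sum_k(\mathcal IaD_s)^k\mathcal IP$, where $\mathcal I=\int_0^t$.

Second, any solution $H_0\in L^2_{\rm loc}$ of $(\partial_t-aD_s)H_0=0$ is an entire function of $z$. Indeed, its mollifications in $s$ are continuous solutions. They are holomorphic in $z$ off finitely many lines, hence entire by Morera's theorem. They converge to $H_0$ in $L^2_{\rm loc}(dx\,ds)$, since $dx=a\,dt$.

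In case (a), $H$ is therefore the sum of a polynomial and of an entire function of $z$. The latter has polynomial growth by the mean value inequality, so it is a polynomial.

In case (b), take $\phi$ for $P=c$. Then $H=e^\phi H_0$ with $H_0$ entire. As a function of $(x,s)$, $\phi$ is locally Lipschitz and satisfies $(\partial_x+i\partial_s)\phi=V$. If $H\ne0$, it follows that
$$\Delta\log|H|\ge\Delta\re\phi=\partial_xV\ge0.$$
So $\log|H|$ and $|H|^2$ are subharmonic, and $|H|\lesssim\langle z\rangle^k$ for some $k$. By Jensen's formula, the measure $\Delta\log|H|$ has finite total mass.

On the other hand, there is $t_1$ with $a(t_1)>0$ and $c(t_1,\cdot)\ne0$. The mass of $\partial_xV$ is at least
$$\int_\rr|V(t_1,s)-V(0,s)|\,ds=\int_\rr\frac{|c(t_1,s)|}{a(t_1)}\,ds=\infty.$$
This contradiction proves (b).
\end{proof}

\end{document}
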